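\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{emp}[theorem]{}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Wild ramification of fields of moduli of covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

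\begin{abstract}
Let $f$ be a cover of the projective line of degree $d$, branched over
$0,1,\infty$. We show that the slopes of its field of moduli at a prime $p$
are at most $\lfloor\log_p d\rfloor+1/(p-1)$. This bound is attained among
the covers of degree at most $d$ whenever wild ramification occurs at all.
It follows from an extension of Fontaine's ramification bound from the
torsion of a Jacobian to all finite quotients of the fundamental group of a
curve.
\end{abstract}

\maketitle

Let $f:Y\to\PP^1$ be a \emph{three-point cover}, that is, a connected finite
cover over $\overline\Q$ which is \'etale outside $0,1,\infty$. Its
\emph{field of moduli} is the number field fixed by the stabilizer of its
isomorphism class. Let $K_d$ be the compositum of the fields of moduli of all
three-point covers of degree at most $d$. This is a finite Galois extension
of $\Q$. How wildly can a prime $p$ ramify in $K_d$?

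We measure the ramification by the largest \emph{slope} $s_p(K_d)$. It is $0$
if $p$ is unramified, and otherwise it is $1$ plus the largest break at $p$
in the upper numbering. So $p$ is wildly ramified exactly when
$s_p(K_d)>1$. Let $G$ be the monodromy group of $f$. By Grothendieck and
Beckmann \cite{Be}, $p$ is unramified in the field of moduli if
$p\nmid|G|$. Building on Raynaud \cite{Ra}, Wewers \cite{We} proved that it
is at most tamely ramified if $p^2\nmid|G|$. These two results cover the
degrees $d<2p$. Obus \cite{Ob1}, \cite{Ob2} bounded the slopes for certain
groups with cyclic Sylow $p$-subgroups. For $d\ge2p$ and arbitrary monodromy,
the only bound I know is the one which comes from the degree of the field,
and it has the size of $\log_p(d!)$. Roberts \cite{Ro} raised the problem of
finding a sharp upper bound, and proposed a conjectural one. The following
theorem solves the problem in terms of $p$ and $d$.\footnote{I was not able to
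consult the exact wording of Roberts's conjecture. So I claim neither that the
formula below is literally his, nor that it had not been guessed before.}

\begin{theorem}\label{main1}
{\rm (Corollary \ref{degree} and Theorem \ref{sharp})}
Let $p$ be a prime. If $d\ge\max(2p,5)$, then
$$ s_p(K_d)=\lfloor\log_p d\rfloor+\frac1{p-1}. $$
For smaller $d$, the prime $p$ is at most tamely ramified in $K_d$.
\end{theorem}

As a consequence, the root discriminant of $K_d$ is at most $\exp(d+o(d))$
(Corollary \ref{disc}).

The upper bound has nothing to do with the number three. Say that a finite
group $G$ has \emph{depth at most $n$} if, in a Sylow $p$-subgroup of $G$, the
subgroups of index at most $p^n$ have trivial intersection. For example, the
symmetric group $S_d$ has depth $\lfloor\log_p d\rfloor$, although the
exponent of $p$ in its order is about $d/(p-1)$. Let $K$ be a complete
discretely valued field of characteristic $0$ and absolute ramification index
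$e$, with algebraically closed residue field of characteristic $p$.

\begin{theorem}\label{main2}
{\rm (Theorem \ref{bound})}
Let $X$ be a smooth projective geometrically connected curve over $K$, let
$D\subset X(K)$ be finite, and let $x\in X(K)\setminus D$. Let
$$\rho:\pi_1((X\setminus D)_{\overline K},x)\longrightarrow G$$
be a continuous homomorphism to a finite group of depth at most $n$, where
$n\ge1$. Then $\rho$ is fixed by the ramification group $G_K^u$ in each of
the following cases:
\begin{enumerate}[\hskip 8pt\rm (a)]
\item the marked curve $(X,D\cup\{x\})$ has good reduction, and
$u>e\bigl(n+\frac1{p-1}\bigr)-1$;
\item $X$ has semi-stable reduction, and $u>e\bigl(n+\frac1{p-1}\bigr)$.
\end{enumerate}
\end{theorem}

For $D=\emptyset$ and $G=\Z/p^n\Z$, part (a) is Fontaine's bound \cite{Fo}
for the $p^n$-torsion of the Jacobian. The bounds do not depend on the genus
or on $D$. They also hold for a field over which the cover has a stable model
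(Corollary \ref{stable}). For odd $p$, part (a) contains the vanishing of
ramification groups in fields of moduli proved in \cite{Ob1}, \cite{Ob2}. It
does not contain the tameness theorem of \cite{We}, which we use only for
$d<2p$.

To prove Theorem \ref{main2}, we put the cover and its conjugate by
$\sigma\in G_K^u$ in one family over a disc. Such a family is constant, so
the two covers are isomorphic. The use of connected discs to detect
ramification groups goes back to Krasner, Deligne \cite{De}, Fontaine
\cite{Fo} and Abbes--Saito \cite{AS}. The radius over which an \'etale cover
of degree $d$ of a disc splits is due to Dwork and Robba \cite{DR}; we reprove
it in terms of the depth. Liu's stable marked hull \cite{Li} supplies a model
on which this radius can be read off, and then the family is built by glueing.

Section 1 treats the splitting radius and its consequence for the model.
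The family is constructed in Section 2. Theorem \ref{main2} and its
corollaries are proved in Section 3. Section 4 exhibits covers which attain
the bound of Theorem \ref{main1}.

\medskip
\noindent{\bf Convention.}
The field $K$ is as above, with residue field $k$ and uniformizer $\pi_K$. The
completion of $\overline K$ is denoted by $C$, and its valuation $v$ is
normalized by $v(p)=1$. Ramification groups and the functions $\varphi,\psi$
are those of \cite{Se}, Chapter IV. In particular
$G_K^u\cap G_L=G_L^{\psi_{L/K}(u)}$ for a finite Galois extension $L/K$. A
\emph{marked model} of a marked curve is a projective semi-stable model on
which the marked points extend to disjoint sections of the smooth locus.
\emph{Good reduction} means that there is a smooth marked model. Formal
schemes are $p$-adic. We fix $n\ge1$ and put
$$\lambda=n+\frac1{p-1}.$$

\section{Covers over small discs}

\begin{remark}\label{depth}
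The depth of a finite group depends only on its Sylow $p$-subgroup, and it
does not increase when we pass to a subgroup. If the Sylow subgroup is abelian
of exponent $p^n$, the depth is $n$. A subgroup of $S_d$ has depth at most
$\lfloor\log_p d\rfloor$. Indeed, in a Sylow subgroup the stabilizers of the
$d$ letters have index at most $d$ and trivial intersection.
\end{remark}

In this section and the next, $X,D,x$ are as in Theorem \ref{main2}, and
$N=D\cup\{x\}$. We fix a regular marked model $\X$ of $(X,N)$ such that the
components of $\X_k$ are smooth. In case (a) we take $\X$ smooth. We also fix
a connected Galois cover $f:Y\to X_{\overline K}$, \'etale outside $D$, whose
group $G$ has depth at most $n$. We mark $Y$ by $M=f^{-1}(N)$.

\begin{lemma}\label{model}
There exist a finite Galois extension $L/K$, over which $Y$, $f$, the action
of $G$ and the points of $M$ are defined, and a regular marked model $\Y$ of
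$(Y,M)$ over $\cO_L$, with the following properties.
\begin{enumerate}[\hskip 8pt\rm (1)]
\item The components of $\Y_k$ are smooth, and $f$ extends to a morphism
$f:\Y\to\X$.
\item If $f$ maps a component $V$ of $\Y_k$ to a point, then
$\deg\omega_{\Y/\cO_L}(M)|_V\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Li}, Corollary 2.20, after a finite extension there is a smallest
marked model of $(Y,M)$ which dominates the normalization of $\X$ in the
function field of $Y$. It satisfies (2). For a component which violates (2) is
a projective line with one node and no marked point, and it could be blown
down (\cite{Li}, Lemma 2.13). Now make a further non-trivial extension, Galois
over $K$, and take the minimal desingularization. Every node is replaced by a
non-empty chain of projective lines, so the components become smooth. The new
components have degree $0$, and the degrees of the old ones do not change.
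\end{proof}

We fix $L$, $\Y$ and a uniformizer $\pi$ of $L$. From now on $Y$ denotes the
curve over $L$.

\begin{emp}\label{charts}{\bf Charts.}
A \emph{chart} of $\X$ is an affine open subscheme $\U=\Spec A$, together with
a function $t\in A$, of one of the following types.
\begin{enumerate}[\hskip 8pt\rm (i)]
\item The map $t:\U\to\mathbb G_m$ is \'etale, and no marked section meets $\U$.
\item The map $t:\U\to\mathbb A^1$ is \'etale. Exactly one marked section
meets $\U$; it lies in $\U$ and is the divisor of $t$.
\item There is a $t'\in A$ for which
$\U\to\Spec\cO_K[t,t']/(tt'-\pi_K)$ is \'etale. There is exactly one node in
$\U$, and no marked section meets $\U$.
\end{enumerate}
The charts cover $\X_k$, and type (iii) does not occur in case (a). On a
chart, $dt/t$ generates $\omega_{\X/\cO_K}(N)$, and the dual derivation
$\delta_t=t\,d/dt$ preserves $A$. Charts $(\V,y)$ of $\Y$ are defined in the
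same way, with $\pi$ in place of $\pi_K$.

Let $(\V,y)$ be a chart of $\Y$ which maps into $(\U,t)$. The function $f^*t$
vanishes only along $\Y_k$ and the marked sections, and $\Y$ is regular. So,
after shrinking $\V$ around a given closed point, $f^*t$ is a unit times a
\emph{monomial}. By this we mean $\pi^c$, $\pi^cy^m$ or $y^my'^{m'}$,
according to the type of $\V$. In particular $f^*(dt/t)$ is a section of
$\omega_{\Y/\cO_L}(M)$. It is a generator on the generic fiber, because $f$ is
tame there and \'etale outside $M$. For a component $V$ of $\Y_k$, let $a(V)$
be the valuation of this section along $V$, normalized by $v(p)=1$. It does not
depend on the chart.
\end{emp}

\begin{lemma}\label{derivation}
Let $(\U,t)$ be a chart of $\X$, and let $A'$ be the integral closure of
$A\otimes\cO_L$ in $L(Y)$. Then there is an integer $c$ such that
$$(p^n\delta_t)^iA'\subseteq\pi^{-c}A'\qquad\text{for all }i\ge0.$$
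\end{lemma}

\begin{proof}
The derivation $\delta_t$ preserves $A'[1/p]$, since $f^*(dt/t)$ generates
$\Omega^1_Y(M)$ over $\U_L$. As $A'$ is normal, it is enough to prove the
assertion for its localization $\cO$ at a minimal prime of $\pi A'$. This is
also the local ring of $\Y$ at the generic point of a component, so $\pi$ is a
uniformizer of $\cO$. Let $\cO_0$ be the local ring of $\X_{\cO_L}$ below $\cO$.

Consider first the intersection $\cO_1$ of $\cO$ with a field between $L(X)$
and $L(Y)$. Let $\kappa_1/\kappa_0$ be the residue extension of
$\cO_1/\cO_0$, and let $p^m$ be its inseparable degree. We claim that
\begin{equation}\label{different}
p^m\delta_t(\cO_1)\subseteq\cO_1 .
\end{equation}
Choose $T\in\cO_0$ whose residue $\bar T$ is a separating variable of
$\kappa_0/k$. Then $\delta_t$ is a unit multiple of $d/dT$. The separable
closure of $\kappa_0$ in $\kappa_1$ is $\kappa_1^{p^m}$. Hence
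$\bar T=\bar y^{p^m}$ for some $y\in\cO_1$ whose residue is a separating
variable of $\kappa_1/k$. Since $\pi$ is a uniformizer of $\cO_1$, this ring
is a localization of an \'etale $\cO_L[y]$-algebra. So the divided powers
$\partial^{[i]}=\partial^i/i!$ of $\partial=d/dy$ preserve $\cO_1$, and
$\partial^{[p^m]}T\equiv1\pmod\pi$. On the other hand,
$$p^m\,\partial^{[p^m]}T=\partial^{[p^m-1]}(\partial T)\in(\partial T)\,\cO_1,$$
because $\partial T$ is a power of $\pi$ times a unit. Thus $\partial T$
divides $p^m$. As $d/dT=(\partial T)^{-1}\partial$, this proves
(\ref{different}). (This bound on the different is well known; compare
\cite{CTT}.)

Let $I\subseteq G$ be the inertia group of $\cO$. The ramification index of
$\cO/\cO_0$ is $1$, so $|I|$ is the inseparable degree of the residue
extension, and $I$ is a $p$-group. For a subgroup $H$ of $I$, the inseparable
degree attached to $L(Y)^H$ is $[I:H]$. Pass to strict henselizations. Then
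$\cO^{sh}$ is finite over $\cO_0^{sh}$, the extension of fraction fields is
Galois with group $I$, and (\ref{different}) shows that $p^n\delta_t$
preserves $(\cO^{sh})^H$ whenever $[I:H]\le p^n$. Let $\cO'$ be the ring
generated by these subrings. It is preserved by $p^n\delta_t$. The subgroups
$H$ in question have trivial intersection, so $\cO'$ has the same fraction
field as $\cO^{sh}$. Therefore $\pi^c\cO^{sh}\subseteq\cO'$ for some $c$, and
the lemma follows.
\end{proof}

We use the following facts on the Berkovich curve $Y_C^{an}$ (see
\cite{BPR}). Each component $V$ of $\Y_k$ defines a point $\eta_V$ with
reduced residue field $k(V)$, and the branches at $\eta_V$ correspond to the
closed points of $V$. The connected components of the complement of the
points $\eta_V$ are the formal fibers of the closed points of $\Y_k$. They are
open discs at smooth points and open annuli at nodes.

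\begin{lemma}\label{disclemma}
Let $(\U,t)$ be a chart of $\X$, and let $Q\in Y(C)\setminus M$ be a point
whose image specializes to $\U_k$. Let $\Delta$ be the open disc
$v(\varepsilon)>\lambda$. Then there is an open immersion
$\phi:\Delta\to Y_C^{an}$ such that
$$\phi(0)=Q,\qquad \phi^*t=t(Q)\exp(\varepsilon).$$
Its image lies in the formal fiber of $\Y$ which contains $Q$.
\end{lemma}

\begin{proof}
For $h\in A'[1/p]$, put
$$\phi^*h=\sum_{i\ge0}(\delta_t^ih)(Q)\,\frac{\varepsilon^i}{i!}.$$
By Lemma \ref{derivation} and the inequality $v(i!)\le i/(p-1)$, the series
converges on $\Delta$. The map $\phi^*$ is a ring homomorphism, and it defines
$\phi$. We have $\phi^*t=t(Q)\exp(\varepsilon)$ with $t(Q)\ne0$. So the image
avoids $M$, and $\phi$ is a section of the \'etale map $t$ over an open disc.
Hence it is an open immersion. If $h\in A$, then $\phi^*h-h(Q)$ has positive
valuation everywhere on $\Delta$, because $\delta_t$ preserves $A$. So all of
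$f(\phi(\Delta))$ specializes to one closed point of $\X_k$.

It remains to see that $\phi(\Delta)$ contains no point $\eta_V$. Suppose that
it contains some. Among them choose $\eta_V$ such that the closed disc
$\Delta_0\subset\phi(\Delta)$ with Gauss point $\eta_V$ contains no other.
Then $V$ is rational, and $f$ maps it to a point. The open residue discs of
$\Delta_0$ represent all the branches at $\eta_V$ except one. They are
connected components of $Y_C^{an}\setminus\{\eta_V\}$, and they contain no
$\eta_{V'}$ and no point of $M$. So they are the formal fibers of smooth
unmarked points. Thus $V$ contains at most one node or marked point, which
contradicts Lemma \ref{model}(2).
\end{proof}

Call an open subset $W$ of $\Y_k$ \emph{plain} if it is affine and
irreducible, contains no node or marked point, and lies in a chart of $\Y$
which maps into a chart $(\U,t)$ of $\X$. Let $B_W$ be the ring of functions on
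$W$ of the formal completion $\widehat\Y$. Since $B_W/\pi B_W$ is a domain,
the $\pi$-adic order defines a valuation $v$ on $B_W$, and every unit of
$B_W[1/p]$ is a power of $\pi$ times a unit of $B_W$. Choose an \'etale
coordinate $y\in B_W$, and write
$$f^*t=\pi^cw,\quad w\in B_W^\times,\qquad w_i=\frac1{i!}\frac{d^iw}{dy^i}\in B_W .$$
If $V$ is the closure of $W$, then $w_1$ is a unit times an element of $\cO_L$
of valuation $a(V)$.

\begin{proposition}\label{taylor}
With this notation and $a=a(V)$, we have $a\le\lambda$ and
$$v(w_i)\ge\lambda-i(\lambda-a)\qquad\text{for all }i\ge1.$$
\end{proposition}

\begin{proof}
Let $Q\in Y(C)$ specialize to $W$. Its formal fiber is the open unit disc with
coordinate $h=y-y(Q)$. By Lemma \ref{disclemma}, $\phi$ identifies $\Delta$
with an open disc $v(h)>\mu$, where $\mu\ge0$. On this disc
$$\sum_{i\ge1}\frac{w_i(Q)}{w(Q)}\,h^i=\exp(\varepsilon)-1 .$$
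So the series on the left is an isomorphism from the disc $v(h)>\mu$ onto the
disc $v>\lambda$. It follows that $a+\mu=\lambda$, and that
$v(w_i(Q))+i\mu\ge\lambda$. For each $i$ we can choose $Q$ with
$v(w_i(Q))=v(w_i)$.
\end{proof}

\section{Deformation of a cover to its conjugate}

Let $u>e\lambda-1$ in case (a), and let $u>e\lambda$ in case (b). In both
cases $u>0$. Let $\sigma\ne1$ be an element of $\Gal(L/K)^u$, and put
$$r=[L:K],\qquad R=\cO_L\langle z\rangle,\qquad \xi=\pi+(\sigma\pi-\pi)z\in R .$$
Since $\sigma$ lies in the wild inertia group, $\xi\in\pi R^\times$.

\begin{lemma}\label{base}
There exist $b\in\cO_L$ with $v(b)>\lambda$ and, with $\beta=bz(z-1)$, a
homomorphism of $\cO_K$-algebras
$$\iota:\cO_L\longrightarrow R/\beta R,\qquad\iota(\pi)=\xi .$$
It specializes to the identity at $z=0$ and to $\sigma$ at $z=1$. In case
{\rm (b)} we can moreover require that the unit $\pi_K/\xi^r$ of $R$ lifts
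$\iota(\pi_K/\pi^r)$.
\end{lemma}

\begin{proof}
We have $\cO_L=\cO_K[T]/(F)$, where $F=T^r-\pi_KE(T)$ is the Eisenstein
polynomial of $\pi$ and $E(0)$ is a unit. Let $v_L$ be the valuation with
$v_L(\pi)=1$, and let $j=v_L(\sigma\pi-\pi)-1$. Then $j\ge\psi_{L/K}(u)$. The
polynomial $F(\xi)=\prod_\tau(\xi-\tau\pi)\in\cO_L[z]$ vanishes at $z=0$ and at
$z=1$. By \cite{Se}, IV, \S3, Lemma 3, its content $b_0$ satisfies
$$v_L(b_0)=\sum_{\tau\in\Gal(L/K)}\min\bigl(v_L(\tau\pi-\pi),\,j+1\bigr)
=r\bigl(\varphi_{L/K}(j)+1\bigr).$$
Thus $v(b_0)\ge(u+1)/e$ and $F(\xi)\in b_0z(z-1)R$. In case (a), take $b=b_0$.
In case (b), take $b=b_0/\pi_K$. Then
$\xi^r/\pi_K=E(\xi)+F(\xi)/\pi_K$ is congruent modulo $\beta$ to
$E(\xi)=\iota(\pi^r/\pi_K)$.
\end{proof}

Let $\overline\fY$ be the base change of $\widehat\Y$ along $\iota$. For a
function $h$ on $\widehat\Y$, we write $\iota(h)$ for its pull-back. Since
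$\iota$ is $\cO_K$-linear, $f$ induces a morphism
$\bar f:\overline\fY\to\widehat\X$ over $\cO_K$. The reduction of
$\overline\fY$ modulo $\pi$ is $\Y_k\times\mathbb A^1_k$. For an open subset $W$
of $\Y_k$, let $\overline\fY_W$ be the open part with underlying space
$W\times\mathbb A^1_k$.

\begin{definition}
A \emph{lift} over $W$ consists of a flat formal $R$-scheme $\fW$ of finite
type, an isomorphism $\fW\otimes R/\beta R\simeq\overline\fY_W$, and an
$\cO_K$-morphism $g:\fW\to\widehat\X$ which extends $\bar f$. Suppose that $W$
is plain, and write $f^*t=\pi^cw$ as above. The lift is \emph{logarithmic} if
$g^*t=\xi^c\wt w$ for some function $\wt w$ which lifts $\iota(w)$.
\end{definition}

This condition is local on $W$, and it does not depend on the chart $t$.
Indeed, locally on $\X$ two chart functions satisfy
$t_2=(\text{unit})\cdot t_1^{\pm1}\pi_K^{i}$, with $i=0$ in case (a). The
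condition is compatible with products and quotients. It holds for units, and
in case (b) it holds for $\pi_K$ by Lemma \ref{base}.

\begin{lemma}\label{exist}
Every closed point of $\Y_k$ has an affine neighborhood $W$ over which there
is a lift $(\fW,g)$ with the following properties.
\begin{enumerate}[\hskip 8pt\rm (1)]
\item The set $W$ is the special fiber of a chart which maps into a chart of
$\X$, and the lift is logarithmic over every plain open subset of $W$.
\item If $W$ contains a marked point, then the marked section of
$\overline\fY_W$ extends to a section of $\fW$ over $R$, and $g$ maps this
section into a marked section of $\X$.
\item The map from the rigid generic fiber of $\fW$ to
$X\times\{v(z)\ge0\}$ is \'etale outside the sections in {\rm (2)} which lie
over $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take charts $(\V,y)$ and $(\U,t)$ as in \ref{charts}, with $f^*t=\mu w$ for a
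monomial $\mu$ and a unit $w$. Let $W=\V_k$. Then $\overline\fY_W$ is \'etale
over the reduction modulo $\beta$ of
$$R\langle y^{\pm1}\rangle,\qquad R\langle y\rangle\qquad\text{or}\qquad
R\langle y,y'\rangle/(yy'-\xi).$$
Let $\fW=\Spf\wt B$ be its unique \'etale lifting over this ring. Let $\wt\mu$
be the monomial $\mu$ with $\pi$ replaced by $\xi$. Choose a lift $\wt w$ of
$\iota(w)$, and put $\wt t=\wt\mu\wt w$. If $\U$ has type (i), then $\mu=1$
and $\wt t$ is a unit. If $\U$ has type (iii), then $f^*t'$ is a unit times the
monomial $\mu'$ such that $\mu\mu'=\pi^r$. In this case put
$$\wt t'=\wt\mu'\,(\pi_K/\xi^r)\,\wt w^{-1}.$$
Then $\wt t\,\wt t'=\pi_K$, and $\wt t'$ lifts $\iota(f^*t')$ by Lemma
\ref{base}. Since the chart is \'etale, there is a unique $g$ which extends
$\bar f$ and satisfies $g^*t=\wt t$ (and $g^*t'=\wt t'$). Property (1) is clear
from the shape of $\wt t$. In (2), take the section $y=0$.

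To prove (3), consider $\gamma=\delta_y(f^*t)/f^*t$. It is a regular function
on $\V$, invertible on the generic fiber. Its valuation along a component $V$
is $a(V)$, which is at most $\lambda$ by Proposition \ref{taylor}. Hence
$\gamma$ divides a power $\pi^l$ with $v(\pi^l)\le\lambda$. The function
$\wt\gamma=\delta_y\wt t/\wt t$ is an integer plus $\delta_y\wt w/\wt w$, and
it lifts $\iota(\gamma)$. So it divides an element of $\xi^l+\beta\wt B$. Since
$v(b)>\lambda$, such an element is $\xi^l$ times a unit. Thus $\wt\gamma$ is
invertible in $\wt B[1/p]$, and the map is \'etale wherever $\wt t\ne0$. This is
the complement of the marked section. At a marked point over $x$ we have
$\wt t=\xi^cy\wt w$, because $f$ is unramified there. So the map is also
\'etale along that section.
\end{proof}

\begin{lemma}\label{unique}
Let $W$ be plain with closure $V$, and let $\alpha\in\cO_L$ have valuation
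$a(V)$. Let $(\fW_1,g_1)$ and $(\fW_2,g_2)$ be logarithmic lifts over $W$. Then
there is a unique $R$-isomorphism $\theta:\fW_1\to\fW_2$ which is the identity
modulo $\beta/\alpha$ and satisfies $g_2\circ\theta=g_1$.
\end{lemma}

\begin{proof}
Put $a=a(V)$. Since $v(b)>\lambda\ge a$, we have $\beta/\alpha\in\pi R$. Both
$\fW_1$ and $\fW_2$ are smooth affine liftings of $\overline\fY_W$, so we can
identify them with one $\Spf\wt B$. Lift the \'etale coordinate $y$ to $\wt B$.
Write $g_1^*t=\xi^c\wt w'$ and $g_2^*t=\xi^c\wt w$, where $\wt w'$ and $\wt w$
lift $\iota(w)$. The divided derivatives $\wt w_i$ of $\wt w$ lift the
$\iota(w_i)$.

The $R$-automorphisms of $\wt B$ which are the identity modulo $\beta/\alpha$
are given by $y\mapsto y+(\beta/\alpha)H$ and Taylor's formula, with
$H\in\wt B$ arbitrary. The chart of $\X$ is \'etale, and in type (iii) the
function $t$ determines $t'$. So the equality $g_2\circ\theta=g_1$ is
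equivalent to $\theta^*\wt w=\wt w'$, that is, to
\begin{equation}\label{hensel}
\sum_{i\ge1}\frac{\wt w_i\,\beta^{i-1}}{\alpha^i}\,H^i=\frac{\wt w'-\wt w}{\beta}.
\end{equation}
The right side belongs to $\wt B$. The coefficient $\wt w_1/\alpha$ is a unit,
because $w_1/\alpha$ is a unit and $v(b)>a$. For $i\ge2$, the function
$\wt w_i$ is divisible by a constant of valuation $\min(v(w_i),v(b))$. By
Proposition \ref{taylor}, this minimum is at least $\lambda-i(\lambda-a)$. So
the coefficient of $H^i$ is divisible by a constant of valuation at least
$$\lambda-i(\lambda-a)+(i-1)v(b)-ia=(i-1)\bigl(v(b)-\lambda\bigr).$$
These numbers are positive and tend to infinity. Hence (\ref{hensel}) has a
unique solution in $\wt B$, by the contraction principle.
\end{proof}

\begin{proposition}\label{family}
Let $U=X\setminus D$ and $S=\Spec R[1/p]$. There is a finite \'etale cover of
$U\times_KS$, together with a trivialization over $x\times S$ indexed by
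$f^{-1}(x)$, whose fibers at $z=0$ and $z=1$ are respectively $f^{-1}(U)$ with
the points of $f^{-1}(x)$, and the conjugate of these data by $\sigma$.
\end{proposition}

\begin{proof}
Cover $\Y_k$ by finitely many open sets $W_i$ as in Lemma \ref{exist}, such
that each node and each marked point lies in only one of them. For $i\ne j$,
the set $W_i\cap W_j$ is a disjoint union of plain open sets. Lemma
\ref{unique} gives isomorphisms between the lifts over these intersections. By
uniqueness they satisfy the cocycle condition. We obtain a flat formal
$R$-scheme $\fY$, a morphism $g:\fY\to\widehat\X$, and disjoint sections
indexed by $M$.

Each element $\beta/\alpha$ is divisible by $\pi$, and it vanishes at $z=0$ and
at $z=1$. So the glueing is the tautological one modulo $\pi$ and at these two
points. Consequently the reduction of $\fY$ is $\Y_k\times\mathbb A^1_k$. Its
fiber at $z=0$ is $\widehat\Y$, with the map $f$ and the marked sections, and
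its fiber at $z=1$ is the conjugate of these data by $\sigma$.

An ample line bundle on $\Y_k\times\mathbb A^1_k$ lifts to $\fY$, because the
group $H^2(\Y_k\times\mathbb A^1_k,\cO)$ vanishes. By Grothendieck's existence
theorem (\cite{EGA}, 5.4.1 and 5.4.5), $\fY$ and $g$ come from a projective
$R$-scheme $\Y'$ and a morphism $\Y'\to\X\times_{\cO_K}R$. The closed points of
$\Y'\times_RS$ are the points of the rigid generic fiber of $\fY$. So Lemma
\ref{exist}(3) shows that the morphism is \'etale over $U\times_KS$. Being
proper, it is finite there, and its degree is $|G|$, as one sees at $z=0$. The
$|G|$ disjoint sections over $x$ give the trivialization.
\end{proof}

\section{Ramification bounds}

Let $U=X\setminus D$ and $\Pi=\pi_1(U_{\overline K},x)$. The rational point
$x$ defines an action of $G_K$ on $\Pi$.

\begin{theorem}\label{bound}
Let $\rho:\Pi\to G$ be a continuous homomorphism to a finite group of depth at
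most $n$. Suppose that either
\begin{enumerate}[\hskip 8pt\rm (a)]
\item $(X,D\cup\{x\})$ has good reduction and $u>e\lambda-1$, or
\item $X$ has semi-stable reduction and $u>e\lambda$.
\end{enumerate}
Then $\rho\circ\sigma=\rho$ for all $\sigma\in G_K^u$.
\end{theorem}

\begin{proof}
In case (b), the curve $(X,D\cup\{x\})$ has a marked model over $\cO_K$
(\cite{Li}, Corollary 2.20). A tame extension $K'/K$ of degree $m>1$
multiplies $e$ by $m$, and $G_{K'}^{mu}=G_K^u$. So we can make such an
extension and desingularize. In both cases we then have a model $\X$ as in
Section 1.

We can suppose that $\rho$ is surjective. It corresponds to a connected
$G$-cover $f:Y\to X_{\overline K}$ with a point over $x$, and this point labels
the fiber $f^{-1}(x)$ by $G$. We must show that the labelled cover is
isomorphic to its conjugate by $\sigma$. Let $L$ be as in Lemma \ref{model}.
If $\sigma$ is trivial on $L$, there is nothing to prove.

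Otherwise, base change the family of Proposition \ref{family} to the integral
$\overline K$-scheme $\overline S=S\otimes_L\overline K$. In characteristic $0$
we have
$$\pi_1(U_{\overline K}\times\overline S)=\pi_1(U_{\overline K})\times\pi_1(\overline S)$$
(\cite{SGA1}, XIII, 4.6). The family is trivial over $x\times\overline S$, so
the second factor acts trivially on its fiber. Thus the family is the pull-back
of a cover of $U_{\overline K}$. The labelling is constant because
$\overline S$ is connected. Hence the labelled fibers at $z=0$ and $z=1$ are
isomorphic.
\end{proof}

\begin{corollary}\label{degree}
Let $f$ be a cover of $\PP^1_{\overline\Q}$ of degree $d$ whose branch points
are rational, and let $p\le d$. Then the slopes at $p$ of the Galois closure of
its field of moduli are at most $\lfloor\log_p d\rfloor+1+1/(p-1)$. For
three-point covers one has
$$s_p(K_d)\le\lfloor\log_p d\rfloor+\frac1{p-1}.$$
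\end{corollary}

\begin{proof}
Let $K$ be the completion of the maximal unramified extension of $\Q_p$, and
fix any embedding $\overline\Q\subset\overline K$. A cover of degree at most
$d$ is given by a homomorphism $\Pi\to S_d$. By Remark \ref{depth}, Theorem
\ref{bound} applies with $e=1$ and $n=\lfloor\log_p d\rfloor$. Part (b) gives
the first assertion. For the second, use part (a), with $x\in\cO_K$ not
congruent to $0$ or $1$.
\end{proof}

\begin{corollary}\label{disc}
For $d\ge2$, the root discriminant of $K_d$ is less than
$$\operatorname{lcm}(1,\dots,d)\prod_{p\le d}p^{1/(p-1)}=\exp(d+o(d)).$$
\end{corollary}

\begin{proof}
The primes $p>d$ are unramified by \cite{Be}. Let $p\le d$, and let $\Gamma$ be
a decomposition group at $p$. The exponent of $p$ in the root discriminant is
$\int_{-1}^\infty(1-|\Gamma^u|^{-1})\,du$. If $p$ is ramified, this is less than
$s_p(K_d)$. Now apply Corollary \ref{degree} and the prime number theorem.
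\end{proof}

\begin{corollary}\label{stable}
Keep the hypotheses of Theorem {\rm\ref{bound}}. Suppose that $\rho$ is
surjective and that the associated curve $Y$ has genus at least $2$. Then there
is a finite Galois extension $K'/K$ with $\Gal(K'/K)^u=1$, over which the
$G$-cover $Y\to X$ is defined and $Y$ has a stable model $\Y^{st}$. In
particular the cover has the stable model $\Y^{st}\to\Y^{st}/G$ over
$\cO_{K'}$.
\end{corollary}

\begin{proof}
Let $\ell\ne p$ be an odd prime, and let $Y'\to Y$ be the maximal abelian
\'etale cover of exponent $\ell$. Then $Y'$ is Galois over $X_{\overline K}$.
Its group $G'$ has the same Sylow $p$-subgroup as $G$, so $G_K^u$ fixes
$\rho':\Pi\to G'$. Let $K'$ be the Galois closure of the field fixed by the
stabilizer of $\rho'$. Then $\Gal(K'/K)^u=1$. The map $\rho'$ extends to
$\pi_1(U_{K'})=\Pi\rtimes G_{K'}$, trivially on $G_{K'}$. So the tower
$Y'\to Y\to X$ descends to $K'$ with constant Galois groups. It follows that
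$G_{K'}$ acts trivially on $H^1(Y_{\overline K},\Z/\ell\Z)$. By Raynaud's
criterion (\cite{SGA7}, IX, 4.7) and \cite{DM}, Theorem 2.4, the curve $Y$ has
stable reduction over $K'$. For the last assertion see \cite{Li}, Remark 4.7.
\end{proof}

\section{Covers with maximal ramification}

\begin{theorem}\label{sharp}
If $d\ge\max(2p,5)$, then $s_p(K_d)=\lfloor\log_p d\rfloor+1/(p-1)$. Otherwise
$s_p(K_d)\le1$.
\end{theorem}

If $d<2p$, then $p^2\nmid d!$, and the second assertion follows from \cite{Be}
and \cite{We}. The only other case is $(p,d)=(2,4)$. Here $K_4=\Q$, since an
enumeration in $S_4$ shows that a three-point cover of degree at most $4$ is
determined by its ramification indices.

Consider the first assertion. The fields $K_d$ increase with $d$. By Corollary
\ref{degree}, it is enough to attain the bound in the degrees
$$2p\ \text{ and }\ p^n\ (n\ge2)\quad\text{for odd }p,\qquad
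5\ \text{ and }\ 2^n\ (n\ge3)\quad\text{for }p=2 .$$
This is done in \ref{ex1}--\ref{ex4}. In the rest of the section, $K$ is the
completion of the maximal unramified extension of $\Q_p$, and
$\overline\Q\subset\overline K$.

\begin{lemma}\label{tower}
\begin{enumerate}[\hskip 8pt\rm (a)]
\item The Galois closure of an extension of $K$ of degree $p$ has an upper
break $\ge1/(p-1)$.
\item Let $F_0\subset F_1\subset\dots\subset F_m$ be finite extensions of $K$,
with absolute ramification indices $e_i$ and $m\ge1$. Suppose that each
$F_i/F_{i-1}$ is cyclic of degree $p$, with break $pe_{i-1}/(p-1)$. Then
$G_{F_0}^u$ does not fix $F_m$ for $u=e_0(m+\frac1{p-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Galois group is a solvable transitive subgroup of $S_p$. So it is
$\Z/p\Z\rtimes\Z/m\Z$ with $m\mid p-1$. The wild break is at least $1$ in the
lower numbering, hence at least $1/m$ in the upper numbering.

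(b) For $j\ge1$, the function $\psi_{F_i/F_{i-1}}$ maps
$e_{i-1}(j+\frac1{p-1})$ to $e_i(j-1+\frac1{p-1})$. Hence
$G_{F_0}^u\cap G_{F_{m-1}}$ is the ramification group of $F_{m-1}$ of index
$pe_{m-1}/(p-1)$. This is the break of $F_m/F_{m-1}$.
\end{proof}

The hypothesis in (b) holds for a step obtained by extracting a $p$-th root of
a uniformizer from a field which contains $\mu_p$. We will also use the
following observation. Let the three-point cover $f$ be a rational function.
Suppose that each of the points $0,1,\infty$ of the source is the only point in
its fiber with its ramification index. Then an isomorphism between $f$ and a
conjugate of $f$ is the identity. So the field of moduli contains the
coefficients of $f$.

\begin{emp}\label{ex1}{\bf Degree $2p$, with $p$ odd.}
Let $p\ge5$, and put $b=(p-1)/2$ and $a=b+2$. We use a polynomial of the
familiar kind attached to trees of diameter four (see \cite{LZ}, Chapter 2).
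Write
$$(1-cT)^{-a}(1-T)^{-b}=\sum_{i\ge0}P_i(c)T^i,\qquad
P_p(c)=\sum_{i=0}^p\binom{a+i-1}{i}\binom{b+p-i-1}{p-i}c^i .$$
Note that $a+b=p+1$. For $b\le i<p$ the first binomial coefficient is divisible
by $p$, and for $0<i<b$ the second one is. So $P_p(c)\equiv c^p+1\pmod p$. The
number $P_p(-1)$ is the coefficient of $T^p$ in $(1-T)^2(1-T^2)^{-a}$, which is
$-2\binom pb$. It is not divisible by $p^2$. Thus $P_p$ is an Eisenstein
polynomial in $c+1$.

Let $c$ be a root of $P_p$. Then $c\ne0,1$ and $[K(c):K]=p$. Put
$$f(T)=(1-cT)^a(1-T)^b\sum_{i<p}P_i(c)T^i .$$
This is a non-constant polynomial of degree at most $2p$, and
$f\equiv1\pmod{T^{p+1}}$. So $f'$ is divisible by $T^p(1-cT)^{a-1}(1-T)^{b-1}$.
Comparing degrees, we see that $f'$ is a constant multiple of this polynomial.
Hence $f$ is a three-point cover of degree $2p$. Since $a>b\ge2$, the points
$0,1,1/c,\infty$ are determined by their images and ramification indices. So the
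field of moduli contains $c$. By Lemma \ref{tower}(a), it has a slope
$\ge1+1/(p-1)$.

For $p=3$, take the classical example $f=\kappa T^3(T-1)^2(T-c)$ (see
\cite{LZ}, Chapter 2). Its other critical points are the roots of
$6T^2-(4+5c)T+3c$. Integrating $f'$ between them shows that the two critical
values agree if $25c^3-12c^2-24c-16=0$, that is, if $(3c)^3=2(c+2)^3$. Choose
$\kappa$ so that this value is $1$. The field of moduli contains $c$, hence a
cube root of $2$. This root has degree $3$ over $K$, and Lemma \ref{tower}(a)
applies.
\end{emp}

\begin{emp}\label{ex2}{\bf Degree $p^n$, with $p$ odd and $n\ge2$.}
Let $\zeta$ be a primitive $p$-th root of unity, let $F=K(\zeta)$, and let
$m=n-1$. The elliptic curve
$$E:\ y^2=T(T-1)(T-\zeta)$$
has split multiplicative reduction over $F$. Its Tate parameter $q$ has
valuation $2$ in $F$. Let $\Lambda\subset E(\overline K)$ be the subgroup
generated by a root $q^{1/p^m}$, and let $E'\to E$ be the isogeny dual to
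$E\to E/\Lambda$. It induces a map $g:E'/\pm\to E/\pm=\PP^1$ of degree $p^m$,
branched exactly over $0,1,\zeta,\infty$. Then $f=g^p$ is a three-point cover of
degree $p^n$.

Suppose that $\sigma\in G_F$ fixes the class of $f$. Then $\sigma g$ is
isomorphic to $\zeta^ig$ for some $i$. Comparing branch loci gives $\zeta^i=1$.
The normalized pull-back of $g$ to $E$ is $E'\to E$. So $\sigma$ fixes the class
of this isogeny, and therefore it fixes $\Lambda$. As $\Lambda$ meets
$\mu_{p^m}$ trivially, $\sigma$ fixes $q^{1/p^m}$.

Since $p$ is odd, $F(q^{1/p^m})$ is generated over $F$ by a $p^m$-th root of a
uniformizer. By Lemma \ref{tower}(b), the class of $f$ is moved by $G_F^{u'}$
for $u'=(p-1)(m+\frac1{p-1})$. The extension $F/K$ is tame of degree $p-1$, so
$G_F^{u'}=G_K^{m+1/(p-1)}$. This gives a slope $\ge n+1/(p-1)$.
\end{emp}

\begin{emp}\label{ex3}{\bf Degree $5$, with $p=2$.}
Let $f=\kappa T^3(T-1)^2/(T-c)$. Besides $0,1,\infty$, its critical points are
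the roots of $4T^2-(5c+2)T+3c$. They coincide for $c=(14+4\sqrt6)/25$. For a
suitable $\kappa$ we get a three-point cover whose field of moduli contains
$\sqrt6$. The extension $K(\sqrt6)/K$ has break $2$, hence slope $3$.
\end{emp}

\begin{emp}\label{ex4}{\bf Degree $2^n$, with $p=2$ and $n\ge3$.}
Let $\nu=2^{n-3}$, and let $\varpi^{2\nu}=2$. The polynomial
$$H(T)=T^3+3T^2-3\varpi T-\varpi$$
has one unit root, and two roots $c,c'$ of valuation $v(\varpi)/2$. We have
$\varpi=c^2(3+c)/(1+3c)$. Put
$$g(T)=\frac{T^3\bigl((1+3c)T-4c\bigr)}{4T-3-c},\qquad f=g^\nu(2-g^\nu).$$
The numerator of $g'$ is $12T^2(T-1)\bigl((1+3c)T-c(3+c)\bigr)$. So $g$ has
index $3$ at $0$ and at $\infty$, and it has two simple critical points, with
values
$$g(1)=1,\qquad g\Bigl(\frac{c(3+c)}{1+3c}\Bigr)=\varpi^2 .$$
The polynomial $w^\nu(2-w^\nu)$ is a three-point cover, and it maps
$0,1,\varpi^2,\infty$ into $\{0,1,\infty\}$. Hence $f$ is a three-point cover of
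degree $8\nu=2^n$. It has index $3\nu$, $4$, $6\nu$ at $0$, $1$, $\infty$
respectively, and none of these indices is repeated in the corresponding fiber.
So the field of moduli contains the finite pole $(3+c)/4$ of $f$. It therefore
contains $c$ and $\varpi$.

The field $K(\varpi)$ is obtained from $K$ by extracting the square root of a
uniformizer $n-2$ times. The extension $K(c)/K(\varpi)$ is quadratic, with
uniformizer $c$. Since $H'(c)=6c(1+c)^2/(1+3c)$, we have $v(c-c')=v(2c)$. So its
break is twice the absolute ramification index of $K(\varpi)$. Lemma
\ref{tower}(b), with $m=n-1$, gives an upper break $\ge n$ over $K$, hence a
slope $\ge n+1$. This completes the proof of Theorem \ref{sharp}. \qed
\end{emp}

\end{document}
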